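\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsubsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}\ }

\newcommand{\on}{\operatorname}
\newcommand{\bC}{\mathbb C}\newcommand{\bR}{\mathbb R}\newcommand{\bG}{\mathbb G}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}\newcommand{\cY}{\mathcal Y}
\newcommand{\fM}{\mathfrak M}\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
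\newcommand{\Bun}{\mathrm{Bun}}\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Nilp}{\mathrm{Nilp}}\newcommand{\Higgs}{\mathrm{Higgs}}
\newcommand{\Neg}{\mathrm{Neg}}\newcommand{\Uns}{\mathrm{Uns}}
\newcommand{\Hom}{\on{Hom}}\newcommand{\cHom}{\mathcal Hom}\newcommand{\At}{\on{At}}
\newcommand{\Ss}{\on{SS}}\newcommand{\dSs}{\on{SS}^{\bullet}}
\newcommand{\sst}{\mathrm{ss}}\newcommand{\one}{\mathbf 1}\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Local Constancy of Sheaves on $\Bun_G$ Beyond the Nilpotent Cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
F\ae rgeman and Kj\ae rsgaard proved that the category of sheaves on $\Bun_G$ with nilpotent singular support is locally constant as the curve varies. We show that nilpotence is largely unnecessary. The universal nilpotent cone extends to a cone that transports every sheaf, up to sheaves which have unstable singular support and receive no maps from nilpotent sheaves. When the quantum parameter is not a root of unity this error vanishes, so the category of \emph{all} twisted sheaves on $\Bun_G(X)$ depends only on the genus of $X$. We also show that in general no closed cone lifts every Higgs bundle uniquely.
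\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $G$ is a connected complex reductive group and $e$ is a field of coefficients. Curves are smooth, projective, connected and of genus $g\geq1$.

\subsection{The Betti automorphic category}

\subsubsection{} Ben-Zvi and Nadler \cite{BN} predicted that the category $\Sh_{\Nilp}(\Bun_G(X))$ of sheaves with nilpotent singular support does not see the complex structure of $X$. For a family of curves $X\to S$, Nadler and Yun \cite{NY1,NY2} lifted the nilpotent cones of the fibers to a closed conic Lagrangian
\[
\Nilp_u\subset T^*\Bun_G(X/S).
\]
They conjectured the following statement, which was proved by F\ae rgeman and Kj\ae rsgaard.

\begin{thm}[\cite{FK}]\label{t:FK}
Let $[G,G]$ be simply connected, $e$ algebraically closed of characteristic $0$, and $S$ a contractible real analytic manifold. For $s\in S$, restriction is an equivalence
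\[
\Sh_{\Nilp_u}(\Bun_G(X/S))\simeq\Sh_{\Nilp}(\Bun_G(X_s)).
\]
\end{thm}

\subsubsection{} The cone $\Nilp_u$ does two jobs here. It forces the fibers of a sheaf to be nilpotent, and it prescribes the $T^*S$-component of the singular support. As Nadler and Yun explain, the second condition acts as a connection. We ask whether one can have the connection without the nilpotence.

\subsection{Removing the nilpotence condition}

\subsubsection{} For $q\in e^\times$, let $\Sh^q$ denote sheaves twisted by the determinant line bundle with monodromy $q$. The untwisted case is $q=1$. No constructibility is assumed.

\begin{defin}
A sheaf $\cF\in\Sh^q(\Bun_G(X_s))$ is \emph{unstable} if $\Ss(\cF)$ contains no semistable Higgs bundle. It is \emph{negligible} if it is unstable and right orthogonal to all nilpotent sheaves. A sheaf on $\Bun_G(X/S)$ is called unstable or negligible if all its fibers are. We write $\Uns\supset\Neg$ for these subcategories.
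\end{defin}

The quotient $\Sh^q/\Neg$ contains $\Sh^q_{\Nilp}$ as a full subcategory. It is much larger: it surjects onto the category of all sheaves on the stack of semistable bundles. Our main result is:

\begin{thm}\label{t:main}
Let $X\to S$ be a family of curves over a contractible $C^\infty$-manifold. There is a closed conic subset $\cC\subset T^*\Bun_G(X/S)$, non-characteristic over $S$, which agrees with $\Nilp_u$ over the nilpotent Higgs bundles and contains exactly one lift of each semistable Higgs bundle, such that the following hold for all $e$, $q$ and $s\in S$.
\begin{enumerate}
\item Restriction induces an equivalence
\[
\Sh^q_{\cC}(\Bun_G(X/S))/\Neg\simeq\Sh^q(\Bun_G(X_s))/\Neg.
\]
\item This equivalence matches the full subcategories $\Sh^q_{\Nilp_u}$ and $\Sh^q_{\Nilp}$.
\item It descends to an equivalence of the quotients by $\Uns$.
\end{enumerate}
\end{thm}

Part (2) contains Theorem \ref{t:FK}, which we do not use.

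\subsubsection{} For generic $q$ no quotient is needed, and the nilpotence hypothesis disappears entirely.

\begin{thm}\label{t:generic}
If $q$ is not a root of unity, every unstable sheaf is zero. Hence restriction is an equivalence
\[
\Sh^q_{\cC}(\Bun_G(X/S))\simeq\Sh^q(\Bun_G(X_s)).
\]
In particular, up to equivalence, $\Sh^q(\Bun_G(X))$ depends only on the genus of $X$.
\end{thm}

The last assertion follows by joining two curves by a path. Away from the nilpotent cone $\cC$ depends on choices, so we do not claim a mapping class group action on the larger categories.

\subsection{Strategy of the proof}

\subsubsection{} As in \cite{FK}, we look for generators that extend over $S$ and have locally constant Hom's. Ours are pushforwards of compactly supported sheaves $A$ from charts of $\Bun_G$. They are of two kinds.
\begin{itemize}
\item Suppose $\Ss(A)$ contains no non-zero covector coming from $\Bun_G$. This condition is open, so it survives a small change of the curve. The pushforward of $A$ has singularities only because $\Bun_G$ is not separated, and the Cartan decomposition shows that they lie in $\Nilp_u$. These objects generate the nilpotent sheaves.
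\item On semistable non-nilpotent Higgs bundles there is a complete, smooth, gauge invariant Hamiltonian connection. If $\Ss(A)$ is close to this locus, we transport $A$ by quantizing the connection.
\end{itemize}

\subsubsection{} Besides \cite{FK}, the closest earlier result is due to Nadler and Shende \cite{NS2}. They prove invariance of microsheaves on the stable nilpotent cone, on non-stacky components where semistability and stability coincide. Kj\ae rsgaard \cite{Kj} showed that in higher rank the standard estimate for $\cHom$ of two nilpotent sheaves can be characteristic over $S$. This is why we estimate $\cHom$ only on charts.

Three further ideas are borrowed. The first kind of generator was suggested by the intrinsic description of constructible nilpotent sheaves in \cite{AGKRRV}. Its construction is a variant of the doubling trick of \cite{Gu,NS1}. The vanishing in Theorem \ref{t:generic} is modelled on work of McGerty and Nevins \cite{MN} on twisted D-modules with unstable microsupport.

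\subsection{Additional results}

\subsubsection{} The cleanest extension of Theorem \ref{t:FK} would use a cone containing exactly one lift of \emph{every} Higgs bundle. No such cone exists.

\begin{thm}\label{t:nogo}
Let $G$ be non-abelian, $g\geq2$, and $S\to\fM_g$ a submersion at some point. Then no closed conic subset of $T^*\Bun_G(X/S)$ maps bijectively to the relative cotangent stack.
\end{thm}

When $q$ is a root of unity, we do not know whether a many-valued cone can give an equivalence with no quotient.

\subsection{Structure of the paper}

Section \ref{s:cone} constructs $\cC$. Section \ref{s:test} contains the singular support estimates, and Section \ref{s:gen} produces the generators. Theorems \ref{t:main}, \ref{t:generic} and \ref{t:nogo} are proved in Sections \ref{s:main}, \ref{s:generic} and \ref{s:nogo}.

\section{Notation and conventions}

\subsubsection{Curves} For $n\geq2$, let $\fM^n$ be the smooth variety classifying a curve, a point $x$, and an isomorphism $nx\simeq\on{Spec}\bC[z]/z^n$. As $S$ is contractible, we may fix compatible $C^\infty$ lifts $S\to\fM^n$ of the map $S\to\fM_g$. Moduli spaces are formed algebraically over some $\fM^n$ and pulled back to $S$. Algebraic adjectives refer to these models.

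We abbreviate $\Bun=\Bun_G(X/S)$ and $\Bun_s=\Bun_G(X_s)$. Theorems \ref{t:main} and \ref{t:generic} can be proved one connected component at a time, and we fix one. Put
\[
\Higgs=T^*_S\Bun,\qquad\Higgs^\times=\Higgs^{\sst}\setminus\Nilp.
\]
A covector lies in $\Nilp_u$ if it pulls back to zero on $\Bun_B(X/S)$ at some Borel reduction. This set is closed and non-characteristic, is compatible with base change, and maps bijectively to $\Nilp$ \cite{NY1}.

\subsubsection{Level atlases} Let $\cU\subset\Bun$ be a quasi-compact open substack. For $n\gg0$, the bundles in $\cU$ with a trivialization over $nx$ form a smooth separated algebraic space $U$. We have $\cU=U/H$ with $H=G(\bC[z]/z^n)$, and we call $U$ a \emph{level atlas}. Over $\fM^n$, its absolute and relative cotangent spaces at a bundle $P$ are
\[
H^0(\At(P)^*\otimes\omega_X(nx))\quad\text{and}\quad H^0(\fg_P^*\otimes\omega_X(nx)),
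\]
where $\At(P)$ is the Atiyah bundle. So the Hitchin map $h$ is defined and $H$-invariant on all of $T^*U$. Fix a norm $|h|$ on its target which is smooth away from $0$ and homogeneous of degree one in the Higgs field.

We write $\mu$ for moment maps. The covectors on $U$ coming from $\Bun$ are those with $\mu=0$. A subset of $T^*\Bun$ or $\Higgs$ is denoted by the same symbol as its pullback to an atlas. Complex covectors are identified with their real parts.

\subsubsection{Higgs bundles}\label{ss:higgs} Let $\Higgs_n$ be the stack of Higgs bundles with a pole of order at most $n$ at $x$. Its semistable locus is open and of finite type, and has a quasi-projective good moduli space $W_n$. Harder--Narasimhan reductions define a $\Theta$-stratification of $\Higgs_n$. For both facts see \cite[Thm.~1]{HZ}. The Hitchin map of $W_n$ is proper; see \cite{AHH} and the proof of \cite[Thm.~5.21]{HZ}.

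We fix a level atlas $U_0\to\cU_0$ whose image contains the bundles underlying $\Higgs^{\sst}$.

\subsubsection{Sheaves} We use stable $\infty$-categories of unbounded complexes; see \cite{RS,Gu} for the theory of \cite{KS} in this setting. Let $\cL=\det R\Gamma(X,\fg_P)$. The twist in $\Sh^q$ is the gerbe obtained from the $\mathbb Z$-gerbe of logarithms of $\cL$ by $1\mapsto q$.

A \emph{chart} is a submersion $p:Y\to\Bun$ from a manifold, landing in a quasi-compact open substack, with a $C^\infty$ trivialization of $p^*\cL$. The functor $p^*:\Sh^q(\Bun)\to\Sh(Y)$ has a left adjoint $p_\sharp$. It differs from $p_!$ by an invertible local system and commutes with base change.

The word ``generate'' refers to colimits and shifts. In a presentable stable category $\cD$, a set of objects generates the left orthogonal $\cA$ of its right orthogonal, and $\cA\to\cD/\cA^\perp$ is an equivalence.

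\subsubsection{Microlocal tools} Let $\dSs$ be the non-zero part of the singular support. A closed conic bound on $\Ss$ defines a presentable subcategory closed under limits and colimits. Besides the estimates of \cite[\S5.4]{KS}, we use three results on a manifold $V$.
\begin{enumerate}
\item[(S1)] \cite[Def.~3.1, Lem.~3.2]{GV} For an open conic set $O$ of non-zero covectors there is a set of compactly supported sheaves with $\dSs\subset O$, the \emph{$O$-lenses}, whose right orthogonal consists of the $\cF$ with $\Ss(\cF)\cap O=\emptyset$.

\item[(S2)] (Tamarkin; \cite[Thm.~1.16]{GS}) Let $u:V\times\bR\to V$ be the projection. Every $\xi\in\Ss(u_!\cF)$ is a limit of covectors $\xi_k$ with $(\xi_k;t_k,\tau_k)\in\Ss(\cF)$ and $\tau_k\to0$.

\item[(S3)] \cite[Thm.~3.7, Rem.~3.9, Props.~3.12, 4.8]{GKS} Let $\Psi_r$ be a smooth family of homogeneous symplectomorphisms of $T^*V\setminus V$, indexed by a pointed contractible manifold $T$ and equal to the identity at the base point. It is quantized by a unique kernel. This kernel extends each $\cF\in\Sh(V)$ to a sheaf $\widetilde\cF$ on $V\times T$, with support proper over $T$ if $\cF$ has compact support. Each functor $\cF\mapsto\widetilde\cF_r$ is an equivalence, and $\dSs(\widetilde\cF_r)=\Psi_r\dSs(\cF)$. The set $\dSs(\widetilde\cF)$ consists of the lifts of the covectors $\Psi_r\xi$, $\xi\in\dSs(\cF)$, that kill the section of $V\times T\to T$ traced by their base points.

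If $\Psi$ is the flow of a Hamiltonian $f\geq0$, there are natural \emph{continuation maps} $\cF\to\widetilde\cF_r$ for $r\geq0$. They are isomorphisms over any open subset of $V$ above which $f$ vanishes on the intermediate singular supports.
\end{enumerate}

\section{Extending the Universal Nilpotent Cone}\label{s:cone}

In this section we construct $\cC$. Sheaves play no role yet.

\subsection{Covectors inseparable from zero}

\subsubsection{} For a level atlas $U$ and $\xi,\zeta\in T^*U$, write $\xi\sim\zeta$ if there are $\xi_k\to\xi$ and $\gamma_k\in H$ with $\gamma_k\xi_k\to\zeta$. This relation is closed and stable under $H\times H$. It implies $h(\xi)=h(\zeta)$.

\begin{lem}\label{l:null}
If $\mu(\xi)=0$ and $\xi\sim\zeta$ with $\zeta$ in the zero section, then $\xi\in\Nilp_u$.
\end{lem}

\begin{proof}
\step1 We first work over $\fM^n$. By curve selection there are $\bC[[t]]$-points of $T^*U$, over one family of curves, which specialize to $\xi$ and $\zeta$ and are conjugate under $H(\bC((t)))$. Write them as sections $v$ and $v'$ of the twisted dual Atiyah bundles of $P$ and $P'$. After inverting $t$ we have an isomorphism $\gamma:P\to P'$ carrying $v$ to $v'$.

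Let $\mathcal O$ be the completed local ring of the family at the generic point of the special fiber. Both bundles are trivial over $\mathcal O$, because $G$-bundles on a curve are generically trivial. By the Cartan decomposition we may choose the trivializations so that $\gamma=t^\nu$ with $\nu$ a dominant coweight.

The trivializations split both Atiyah bundles as $\fg\oplus T_X$. Since $t^\nu$ is constant along the curve, $\gamma$ acts by $\on{Ad}(t^\nu)\oplus\on{id}$. It therefore takes an integral section $a$ of $\mathfrak b\oplus T_X$ to an integral section. As $v'\equiv0$ modulo $t$, we get
\[
v(a)=v'(\gamma a)\equiv0\pmod t.
\]
On the special fiber the trivialization gives a generic $B$-reduction. It extends to a reduction $P_B$ on the whole curve, and we have shown that $\xi$ kills $\At(P_B)$. The group $H^1(\At(P_B)(-nx))$ surjects onto the tangent space of $\Bun_B$. Hence $\xi\in\Nilp_u$.

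\step2 Now work over $S$. Write $\gamma_k\xi_k$ as the sum of $\kappa_k\in T^*S$ and the pullback of a covector $\zeta'_k$ on the atlas over $\fM^n$, both tending to zero. Then $\xi_k$ is the sum of $\kappa_k$ and the pullback of $\xi_k'=\gamma_k^{-1}\zeta_k'$.

The relative parts of the $\xi'_k$ converge. If the $\xi'_k$ were unbounded, rescaling would give a non-zero covector pulled back from $\fM^n$ to which Step 1 applies. This is impossible, as $\Nilp_u$ is non-characteristic. So a subsequence converges. By Step 1 its limit lies in $\Nilp_u$, and it pulls back to $\xi$.
\end{proof}

\subsection{A Kempf--Ness function}

\subsubsection{}\label{ss:KN} Fix $n\geq0$. Choose a level atlas $U\to\cU$, of any sufficiently high level, whose image contains the bundles underlying $\Higgs_n^{\sst}$. Embed its group $H$ in $K=GL_m$ and put $U'=U\times^HK$. This is a separated space and a $K$-torsor over $\cU$. Let $Q$ be its pullback to $\Higgs_n^{\sst}$. A function on $Q$ is called smooth if it locally extends smoothly to an ambient manifold.

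\begin{lem}\label{l:KN}
There is a smooth function $\rho:Q\to\bR_{\geq0}$ such that $Q\to W_n\times\bR$ is proper, with the following property. Over each compact subset of $W_n$ there is a number $R$ such that every $K$-orbit meets $\{\rho<R-1\}$, and $\rho$ has no critical point along an orbit in $\{\rho\geq R\}$.
\end{lem}

\begin{proof}
The map $Q\to W_n$ is a good quotient, hence affine. Cover $W_n$ by finitely many affine open sets. Choose equivariant closed embeddings $v_i$ of their preimages into representations with $U(m)$-invariant norms, and a subordinate partition of unity $\beta_i$. Then $\rho=\sum\beta_i\|v_i\|^2$ is proper over $W_n$.

On a fiber over $W_n$, the function $\rho$ is the squared norm of an equivariant closed embedding. By \cite{KN}, the critical points along orbits are the points where $\rho$ attains its minimum on the fiber, and every orbit closure contains one. This minimum is locally bounded on $W_n$, because compact subsets of an affine quotient are images of compact sets \cite{Ne}.
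\end{proof}

Taking $n=0$ and using properness of the Hitchin map, we obtain the following for each level atlas with $\cU\supset\cU_0$:
\begin{equation}\label{eq:cpt}
\text{over a compact subset of $S$, the set $\Higgs^{\sst}\cap\{|h|=1\}$ is compact modulo $H$.}
\end{equation}
That is, it is the union of the $H$-translates of a compact subset.

\subsection{A connection on semistable Higgs bundles}

\subsubsection{} Let $\theta$ be the canonical $1$-form of $T^*U_0$. A smooth section $\sigma$ of $T^*U_0\to T^*_SU_0$ over an open set defines a connection on that set over $S$. Its horizontal spaces are the orthogonals of the fibers for $d\sigma^*\theta$. In product coordinates, transport along a path $s(r)$ is the flow of the Hamiltonian $-\langle\sigma,\dot s\rangle$. Fix $s_0\in S$.

\begin{prop}\label{p:conn}
There are $H\times\bR_{>0}$-stable open sets $D\subset T^*U_{0,s_0}\times S$ and $\Omega\subset T_S^*U_0\setminus U_0$, and an equivariant fiberwise symplectic diffeomorphism $\Phi:D\to\Omega$ over $S$, such that $D$ contains $\Higgs_{s_0}^\times\times S$ and
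\[
\Phi(\Higgs^\times_{s_0}\times S)=\Higgs^\times=\Omega\cap\mu^{-1}(0).
\]
\end{prop}

\begin{proof}
Let $n$ be the level of $U_0$. The lifts of a Higgs field to a section of $\At(P)^*\otimes\omega_X(nx)$ form a torsor over $\Higgs_n$ under the vector bundle $T^*\fM^n$. The preimage in $\Higgs_n^{\sst}$ of an affine open subset of $W_n$ has no higher coherent cohomology, so the torsor has a section there. Patch these sections by a partition of unity on $W_n$ and pull back to $S$. We get a smooth $H$-invariant section $\sigma'$ over the semistable part of $T^*_SU_0$. On the part $\Omega'$ where in addition $h\neq0$, the section
\[
\xi\mapsto|h(\xi)|\cdot\sigma'(\xi/|h(\xi)|)
\]
is smooth, invariant and homogeneous.

Its parallel transport is symplectic and commutes with $H\times\bR_{>0}$. So it preserves the canonical $1$-forms of the fibers, hence $\mu$, and hence $\Higgs^\times=\Omega'\cap\mu^{-1}(0)$. By \eqref{eq:cpt}, along a compact path the trajectories in $\Higgs^\times$ exist for a uniform positive time. They therefore exist along the whole path.

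A smooth contraction of $S$ gives a path from $s_0$ to each $s$. Let $\Phi$ be transport along these paths, $D$ its domain of definition and $\Omega$ its image.
\end{proof}

\subsubsection{} From now on $\sigma:\Omega\to T^*U_0$ denotes the following section: $\sigma(\Phi_s\xi)$ is the lift that kills the local section of $U_0\to S$ traced by the base point of $\Phi_s\xi$. It is smooth, invariant and homogeneous. The form $\Phi^*\sigma^*\theta$ is pulled back from $T^*U_{0,s_0}$, so the parallel transport of $\sigma$ is $\Phi_s\Phi_{s'}^{-1}$. Put
\[
\cC^\times=\sigma(\Higgs^\times)\subset T^*\Bun.
\]

\subsection{The cone}

\subsubsection{} Let $\cC'$ be the set of $\xi\in T^*\Bun$ with the following property. In every level atlas whose image contains $\cU_0$ and the base point of $\xi$, we have $\xi\sim\zeta$ for some $\zeta$ in $\cC^\times$ or in the zero section. Define
\[
\cC=\Nilp_u\cup\overline{\cC'}.
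\]

\begin{prop}\label{p:cone}
The closed conic set $\cC$ equals $\cC^\times$ over $\Higgs^\times$ and equals $\Nilp_u$ over $\Nilp$. In particular it is non-characteristic over $S$.
\end{prop}

\begin{proof}
Clearly $\cC^\times\subset\cC'$. Let $\xi\in\cC'$ lie over $\Higgs^\times$, and choose $\zeta\sim\xi$ as above in the atlas $U_0$. Since $h(\zeta)\neq0$, we have $\zeta\in\cC^\times$. Above $\Omega$, the difference between a covector and the $\sigma$-lift of its relative part is a continuous $H$-invariant function to $T^*S$. It vanishes at $\zeta$, hence at $\xi$. As $\Higgs^\times$ is open, this proves the first claim.

Next let $\xi\in\overline{\cC'}$ satisfy $h(\xi)=0$. In a fixed large atlas, write $\xi=\lim\xi_k$ with $\xi_k\in\cC'$ and $\xi_k\sim\zeta_k$. If infinitely many $\zeta_k$ are zero, we conclude by Lemma \ref{l:null} and the closedness of $\Nilp_u$. Otherwise $\zeta_k\in\cC^\times$ and $|h(\zeta_k)|\to0$. By \eqref{eq:cpt} and the homogeneity of $\sigma$, suitable $H$-translates of a subsequence of the $\zeta_k$ converge to a point of the zero section. Since $\sim$ is closed, Lemma \ref{l:null} applies to $\xi$.
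\end{proof}

\section{Test Sheaves}\label{s:test}

\subsection{Singular support of the pushforward}

\subsubsection{} In this section we work over an open subset $S'\subset S$.

\begin{defin}
A \emph{test sheaf} is a sheaf $A$ on a chart $p:Y\to\Bun|_{S'}$ whose support is proper over $S'$ and which is of one of two types.
\begin{enumerate}
\item[(I)] $\dSs(A)$ contains no covector coming from $\Bun$.
\item[(II)] $Y$ is open in $U_0$ and $\dSs(A)\subset\sigma(\Omega)$.
\end{enumerate}
\end{defin}

In both cases $A$ is non-characteristic over $S'$.

\begin{prop}\label{p:push}
The singular support of $p_\sharp A$ lies in $\Nilp_u$ if $A$ has type (I), and in $\cC$ if $A$ has type (II).
\end{prop}

\begin{proof}
Let $\xi\in\Ss(p_\sharp A)$. Let $U$ be any level atlas whose image contains $p(Y)$, $\cU_0$ and the base point of $\xi$. Consider
\[
Y\xleftarrow{\ a\ }Z=Y\times_{\Bun}U\xrightarrow{\ b\ }U.
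\]
Locally on $U$, the pullback of $p_\sharp A$ is $b_!(a^*A\otimes\cK)$ for an invertible local system $\cK$.

The map $a$ is an $H$-torsor. Give $Z$ an $H$-invariant Riemannian metric that dominates the pullback of a complete metric on $Y$. Such a metric is complete, so $Z$ carries a smooth proper function $\ell$ with bounded differential. Apply the estimate for proper pushforward to $(b,\ell)$, followed by (S2). We obtain $z_k\in Z$, covectors $\eta_k\in\Ss(A)$ at $a(z_k)$, and $\xi_k\to\xi$ at $b(z_k)$, such that
\[
|a^*\eta_k-b^*\xi_k|\to0.
\]
The points $a(z_k)$ stay in a compact set. After passing to a subsequence, there are $\gamma_k\in H$ such that $\gamma_kz_k$ converges. Put $\zeta_k=\gamma_k\xi_k$. By invariance, $a^*\eta_k-b^*\zeta_k\to0$ at $\gamma_kz_k$.

Let $r_k=\max(1,|\zeta_k|)$. We may assume that $\zeta_k/r_k\to\zeta$. Then $\eta_k/r_k\to\eta\in\Ss(A)$ with $a^*\eta=b^*\zeta$. So $\eta$ and $\zeta$ come from a single covector on $\Bun$. It is zero in type (I), and it is zero or lies in $\cC^\times$ in type (II).

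If $r_k\to\infty$, then $\zeta\neq0$ while $h(\zeta)=\lim h(\xi_k/r_k)=0$. This is impossible in both types. So we may assume that $r_k\to r<\infty$, and then $\xi\sim r\zeta$. In type (I) we apply Lemma \ref{l:null}. In type (II) we have $p(Y)\subset\cU_0$, so every atlas in the definition of $\cC'$ is allowed, and $\xi\in\cC'$.
\end{proof}

\subsection{Local constancy of Hom}

\subsubsection{} Call $\cE\in\Sh^q_\cC(\Bun|_{S'})$ \emph{parallel} if the map
\[
\Hom(\cE|_{S''},\cF)\to\Hom(\cE_s,\cF_s)
\]
is an isomorphism for all contractible open $S''\subset S'$, all $s\in S''$ and all $\cF\in\Sh^q_\cC(\Bun|_{S''})$. Parallel objects are closed under colimits. The condition says that the pushforward of $\cHom(\cE,\cF)$ to the base is locally constant with the expected stalks, so it is local on $S'$.

\begin{prop}\label{p:parallel}
For every test sheaf $A$, the object $p_\sharp A$ is parallel.
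\end{prop}

\begin{proof}
We claim that $\cHom(A,p^*\cF)$ is non-characteristic over $S$. In product coordinates write covectors as $(y;\xi,\kappa)$, with $y\in Y$ and $\kappa\in T^*S$. Let $(y;0,\kappa)$ lie in the singular support. By \cite[Cor.~6.4.5, Rem.~6.2.8]{KS} there are $(y_k;\xi_k,\kappa_k)\in\Ss(p^*\cF)$ and $(y'_k;\xi'_k,\kappa'_k)\in\Ss(A)$ with
\[
y_k,y'_k\to y,\quad\xi_k-\xi'_k\to0,\quad\kappa_k-\kappa'_k\to\kappa,\quad|y_k-y'_k|\,|\xi_k|\to0.
\]
Both sheaves are non-characteristic, so $\kappa_k=O(|\xi_k|)$ and $\kappa'_k=O(|\xi'_k|)$. If a subsequence of $\xi_k$ tends to zero, then $\kappa=0$.

Otherwise we may assume that $\xi_k$ and $\xi_k'$ have a common limiting direction. This cannot happen in type (I). In type (II) the direction lies in $\Omega$. By Proposition \ref{p:cone}, both sequences eventually lie on the graph of the smooth homogeneous section $\sigma$. Thus
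\[
|\kappa_k-\kappa'_k|=O\bigl(|\xi_k-\xi'_k|+|y_k-y'_k|\,|\xi_k|\bigr)\to0,
\]
which proves the claim.

The support of $\cHom(A,p^*\cF)$ is proper over the base, so its pushforward is locally constant. On non-characteristic sheaves $i_s^*$ and $i_s^!$ agree up to shift. Since $i_s^!\cHom(A,p^*\cF)=\cHom(i_s^*A,i_s^!p^*\cF)$, the stalk at $s$ is $\Hom(A_s,p^*\cF_s)$.
\end{proof}

\section{Generators}\label{s:gen}

We now show that test sheaves are plentiful. It matters that each of the two propositions below gives a single neighborhood for a whole set of objects.

\subsection{Away from the nilpotent cone}

\subsubsection{} We begin with type (II).

\begin{prop}\label{p:genII}
Every $s_1\in S$ has a neighborhood $S'$ carrying a set of test sheaves $A$ of type (II) with the following property. For each $s\in S'$, the right orthogonal of the objects $(p_\sharp A)_s$ consists of the $\cF$ with $\Ss(\cF)\cap\Higgs^\times=\emptyset$.
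\end{prop}

\begin{proof}
By \eqref{eq:cpt} we can choose finitely many relatively compact balls $V_j\subset U_{0,s_1}$ and open cones $O_j\subset T^*V_j\cap\Omega$, relatively compact in $T^*V_j\cap\Omega$ modulo scaling, whose $H$-translates cover $\Higgs^\times_{s_1}$. For a small ball $S'$ centered at $s_1$, extend the $V_j$ to charts $V_j\times S'\subset U_0$.

Consider the Hamiltonian of $\sigma$ along the segment from $s_1$ to $s$. Multiply it by a bump function on the cosphere bundle of $V_j$ which is supported in $\Omega$ and equals $1$ near $\overline{O_j}$. We get a smooth family $\Psi_s$ of homogeneous symplectomorphisms. If $S'$ is small, it agrees with $\Phi_s\Phi_{s_1}^{-1}$ on $O_j$.

By (S3), each $O_j$-lens extends to a test sheaf of type (II). By (S1) and (S3), $\cF$ is right orthogonal to the resulting objects at $s$ if and only if $\Ss(p^*\cF)$ avoids all the $\Psi_s(O_j)$. These sets lie in $\Omega$, and their $H$-translates cover $\Higgs_s^\times$.
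\end{proof}

\subsection{Exhausting the nilpotent cone}

\subsubsection{} To reach unstable nilpotent Higgs bundles we modify them at $x$. Let $\lambda$ be a dominant element of the coroot lattice. Choose a $G[[z]]$-equivariant resolution of the Schubert variety $\on{Gr}_{\leq\lambda}$. It defines a Hecke correspondence $\cY$, classifying a bundle $P$ and a resolved modification $P'$ at $x$. The map to $P$ is smooth and the map to $P'$ is proper. A Higgs field on $P$ gives one on $P'$, with a pole of order at most some $n$ depending on $\lambda$.

Let $\Higgs^{\leq\lambda}\subset\Higgs$ be the open conic set of Higgs bundles that become semistable on some $P'$. For $\lambda=0$ this is $\Higgs^{\sst}$.

\begin{lem}\label{l:cover}
The sets $\Higgs^{\leq\lambda}$ cover $\Higgs$.
\end{lem}

\begin{proof}
It suffices to modify a given bundle $P$ into a semistable one. For $g\geq1$ the unstable strata have positive codimension, so the component of $P_{\mathrm{ad}}$ contains a semistable $G_{\mathrm{ad}}$-bundle. Both bundles are trivial away from $x$ by \cite{DS}. They therefore differ by a point of the neutral component of $\on{Gr}_{G_{\mathrm{ad}}}$, which lifts to some $\on{Gr}_{\leq\lambda}$.
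\end{proof}

\subsubsection{}\label{ss:Y} Take $U'$, $K$ and $Q$ as in \S\ref{ss:KN} for this $n$. Form $\cY\times_{\Bun}U'$ using $P'$, and let $Y$ be the circle bundle $\cL_P^\times/\bR_{>0}$ over it. The map $p:Y\to\Bun$ given by $P$ is a chart, and it is $K$-invariant. So the moment map $\mu$ of $K$ vanishes on covectors coming from $\Bun$.

Let $N\subset T^*_SY$ be the pullback of $\Nilp$. Let $\widetilde O\subset T_S^*Y$ be the complement of the closed set of covectors that come from $\Bun$ and are unstable on $P'$. Put $O=N\cap\widetilde O$.

The space $O$ is closed in $Y\times_{U'}Q$, so the equivariant map $O\to Q$ is proper. It lands over the zero Hitchin fiber of $W_n$, which is proper over $S$. Pull back the function of Lemma \ref{l:KN} to $O$ and extend it to a smooth function $\rho$ on $\widetilde O$. We obtain:
\begin{enumerate}
\item[(a)] $O$ surjects onto $\Nilp\cap\Higgs^{\leq\lambda}$, and the covectors of $\widetilde O$ coming from $\Bun$ lie over $\Higgs^{\leq\lambda}$.
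\item[(b)] The sublevel sets of $\rho|_O$ are proper over $S$.
\item[(c)] Locally on $S$ there is an $R$ such that every orbit in $O$ meets $\{\rho<R-1\}$, and the fiberwise Poisson bracket $\{\rho,\mu\}$ does not vanish on $O\cap\{\rho\geq R\}$.
\end{enumerate}

\subsection{Nilpotent generators}

\subsubsection{} Let $\cD_s\subset\Sh^q(\Bun_s)$ be the presentable subcategory defined by $\Ss(\cF)\cap\Higgs^{\leq\lambda}\subset\Nilp$.

\begin{prop}\label{p:genI}
Every $s_1\in S$ has a neighborhood $S'$ carrying a set of test sheaves $A$ of type (I) with the following property. For each $s\in S'$, an object $\cF\in\cD_s$ is right orthogonal to the $(p_\sharp A)_s$ if and only if $\Ss(\cF)\cap\Higgs^{\leq\lambda}=\emptyset$.
\end{prop}

\begin{proof}
\step1 We choose a Hamiltonian. Fix $R$ as in (c) near $s_1$, and let $Z$ be the compact set $O_{s_1}\cap\{\rho\leq R+1\}$. Take a relatively compact open set $V\subset Y_{s_1}$ with $Z\subset T^*V$, and a product neighborhood $V\times S'\subset Y$. We regard $N_s$ and $\mu_s$ as living on $T^*V$. Write $\rho_1=\rho|_{s_1}$.

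Let $\chi$ be smooth, equal to $1$ on $(-\infty,R]$ and to $0$ on $[R+1,\infty)$, with $\chi'<0$ in between. Let $\beta\geq0$ be smooth, compactly supported in $\widetilde O_{s_1}\cap T^*V$, and equal to $1$ near $Z$. Put $f=\beta\cdot\chi(\rho_1)$. Using (b), shrink $S'$ so that for $s\in S'$
\begin{equation}\label{eq:f}
\on{supp}f\subset\widetilde O_s,\qquad f=1\text{ near }O_s\cap\{\rho\leq R-1\}.
\end{equation}

On the non-zero covectors $(\xi;t,\tau)$ of $V\times\bR$, define $\hat f=\tau f(\xi/\tau)$ for $\tau>0$ and $\hat f=0$ otherwise. Its flow preserves $\{\tau=1\}=T^*V\times\bR$ and covers the flow of $f$. Where $df(\xi)=0$, the time $\eps$ flow is $(\xi,t)\mapsto(\xi,t+\eps f(\xi))$. Let $L_s\subset T^*V\times\bR$ be the union of $(N_s\cap\on{supp}f)\times\{0\}$ and its image at time $\eps$.

\step2 We claim that, for small $\eps>0$ and $S'$, and for all $s,s'\in S'$,
\begin{equation}\label{eq:L}
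L_s\cap\{\mu_s=0\}\subset\{t=0\}\cup\{t=\eps\},\qquad L_s\cap\{\mu_{s'}=0\}\cap\{t=\eps/2\}=\emptyset.
\end{equation}
By (c), there is a compact neighborhood $Z'$ of $Z$, inside the interior of $\{\beta=1\}$, such that $\{\rho_1,\mu_s\}\neq0$ on $Z'\cap\{\rho_1\geq R\}$ for $s$ near $s_1$. By compactness there is an $r_0>0$ such that flowing a point of this set by $\rho_1$, for a time $0<|r|\leq r_0$, changes the value of $\mu_s$. Also $N_s\cap\on{supp}f\subset Z'$ for $s$ near $s_1$.

Let $\xi\in N_s\cap\on{supp}f$. For small $\eps$, the flow of $f$ moves $\xi$ along the flow of $\rho_1$ for time $\eps\chi'(\rho_1(\xi))$, of absolute value at most $r_0$. If this time is non-zero, the endpoint has $\mu_s\neq0$. If it is zero, then $df(\xi)=0$ and $f(\xi)\in\{0,1\}$. This proves the first assertion. The second follows for $s=s'=s_1$, and then for nearby $s,s'$ by compactness.

\step3 We construct the test sheaves. For $s\in S'$ and $\cF\in\cD_s$, put $\cF^0=p^*\cF|_V\boxtimes\one_{t\geq0}$. In $\{\tau>0\}$ its singular support is exactly $\Ss(p^*\cF)\times\{t=0\}$. Indeed, it differs from $p^*\cF\boxtimes\one_{t=0}$ by a sheaf with singular support in $\{\tau\leq0\}$.

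Let $\cF^\eps$ be the transport of $\cF^0$ by the flow of $\hat f$, and let $\widetilde A$ be the fiber of the continuation map $\cF^0\to\cF^\eps$. By (S3), $\widetilde A$ has compact support.

The continuation map is an isomorphism on a lens $\Sigma$ for the complement of $\on{supp}\hat f$. Since transport is an equivalence, naturality gives $\Hom(\Sigma,\widetilde A)=0$. Thus $\dSs(\widetilde A)\subset\on{supp}\hat f$ by (S1). By (a) and \eqref{eq:f}, $\Ss(p^*\cF)\cap\on{supp}f\subset N_s$. Therefore
\[
\dSs(\widetilde A)\subset\bR_{>0}\cdot L_s.
\]
Put $A_\cF=\widetilde A|_{t=\eps/2}$. By \eqref{eq:L} this restriction is non-characteristic, and $\mu_{s'}\neq0$ on $\dSs(A_\cF)$ for all $s'\in S'$. So $A_\cF\boxtimes\one_{S'}$ is a test sheaf of type (I).

We take these sheaves for all $s\in S'$ and all $\cF$ in a set of generators of $\cD_s$. As $\cF\mapsto A_\cF$ preserves colimits, allowing all $\cF\in\cD_s$ does not change the right orthogonal.

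\step4 For $s'\in S'$ and $\cG\in\Sh^q(\Bun_{s'})$, let $M$ be the pushforward of $\cHom(\widetilde A,p^*\cG\boxtimes\one_\bR)$ to $\bR$. It has compact support, and its costalk at $\eps/2$ is a shift of $\Hom(A_\cF,p^*\cG)$. By \cite[Props.~5.4.4, 5.4.14]{KS}, $\dSs(M)$ lies in $\{\tau<0\}$. Moreover it is empty over $t$ unless $(\xi,t)\in L_s$ for some $\xi\in\Ss(p^*\cG)$.

Suppose $\Ss(\cG)$ avoids $\Higgs^{\leq\lambda}$. By (a) and \eqref{eq:f}, $M$ is locally constant, hence zero. This proves the ``if'' direction.

Conversely, let $\cF\in\cD_s$ be right orthogonal to the test objects, and take $\cG=\cF$. By \eqref{eq:L}, $M$ is locally constant away from $\{0,\eps\}$. It vanishes at $\eps/2$, so it is supported on $\{0,\eps\}$. A non-zero skyscraper is singular in both codirections, so $M=0$. Hence
\[
\Hom(\widetilde A,\cF^0)=\Gamma((0,\infty),M)=0,
\]
and $\cF^0$ is a direct summand of $\cF^\eps$.

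Let $\xi$ lie in the interior of $\{f=1\}$, where the flow is translation in $t$. Then $(\xi;0,1)\notin\Ss(\cF^\eps)$. So $(\xi;0,1)\notin\Ss(\cF^0)$, that is, $\xi\notin\Ss(p^*\cF)$. By \eqref{eq:f} and (c), every orbit in $O_s$ contains such a $\xi$. By (a), $\Ss(\cF)$ avoids $\Nilp\cap\Higgs^{\leq\lambda}$. Since $\cF\in\cD_s$, it avoids all of $\Higgs^{\leq\lambda}$.
\end{proof}

\section{Local Constancy}\label{s:main}

\subsection{From local to global}

\subsubsection{} A \emph{block} is a family of subcategories $\cB_s\subset\Sh^q(\Bun_s)$ with the following property. Each point of $S$ has a neighborhood $S'$ carrying a set of parallel objects whose fibers generate $\cB_s$ for every $s\in S'$. Let $\cP_\cB(S')$ be the category of parallel objects over $S'$ with all fibers in $\cB$.

\begin{lem}\label{l:block}
For a block $\cB$ and $s\in S$, restriction $\cP_\cB(S)\to\cB_s$ is an equivalence. If the local generators have singular support in $\Nilp_u$, so does every object of $\cP_\cB(S)$.
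\end{lem}

\begin{proof}
The conditions defining $\cP_\cB$ are local, so it is a sheaf of categories. Let $S''$ be a contractible open subset of one of the neighborhoods $S'$, and let $s\in S''$. The functor $\cP_\cB(S'')\to\cB_s$ is fully faithful, preserves colimits, and has generators in its image. So it is an equivalence, and the local generators generate its source. This gives the second claim. It also shows that $\cP_\cB$ is locally constant, hence constant on the contractible manifold $S$.
\end{proof}

\subsubsection{} By Propositions \ref{p:push}, \ref{p:parallel}, \ref{p:genII} and \ref{p:genI}, the following are blocks:
\begin{itemize}
\item $\cB_s^\times$, the left orthogonal of the sheaves whose singular support avoids $\Higgs^\times$;
\item $\cB_s^\lambda$, the left orthogonal inside $\Sh^q_{\Nilp}(\Bun_s)$ of the nilpotent sheaves whose singular support avoids $\Higgs^{\leq\lambda}$.
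\end{itemize}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{t:main}]
The geometric properties of $\cC$ were proved in Proposition \ref{p:cone}.

\step1 Fix a set of blocks. Let $\cA\subset\Sh^q_\cC(\Bun)$ be generated by the corresponding categories $\cP_\cB(S)$, and let $\cA_s$ be generated by the $\cB_s$. All objects of $\cA$ are parallel. By Lemma \ref{l:block}, restriction $\cA\to\cA_s$ is an equivalence. For the same reason, $\cF\in\cA^\perp$ if and only if $\cF_s\in\cA_s^\perp$ for one $s$, or equivalently for all $s$. So restriction induces an equivalence
\begin{equation}\label{eq:quot}
\Sh^q_\cC(\Bun)/\cA^\perp\simeq\cA\simeq\cA_s\simeq\Sh^q(\Bun_s)/\cA_s^\perp.
\end{equation}

\step2 Take the blocks $\cB^\lambda$ for all $\lambda$. By Proposition \ref{p:genI} and Lemma \ref{l:cover}, $\cA_s=\Sh^q_{\Nilp}(\Bun_s)$. By Lemma \ref{l:block}, $\cA\subset\Sh^q_{\Nilp_u}(\Bun)$. An object of $\Sh^q_{\Nilp_u}(\Bun)$ has nilpotent fibers, so it vanishes if it lies in $\cA^\perp$. Hence $\cA=\Sh^q_{\Nilp_u}(\Bun)$.

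\step3 Take the blocks $\cB^\times$ and $\cB^0$. Orthogonality to $\cB^\times_s$ says that $\Ss(\cF)\cap\Higgs^{\sst}\subset\Nilp$, which is the definition of $\cD_s$ for $\lambda=0$. Proposition \ref{p:genI} then gives $\cA_s^\perp=\Uns$, and \eqref{eq:quot} is (3).

\step4 Take all the blocks. By Steps 2 and 3, $\cA_s^\perp=\Neg$, and \eqref{eq:quot} is (1). The categories $\cA$ and $\cA_s$ contain those of Step 2, which gives (2).
\end{proof}

\section{Generic Level}\label{s:generic}

\subsection{A local vanishing lemma}

\subsubsection{} Let $S^1$ act linearly on $V^0\oplus V'$, with fixed subspace $V^0$. Let $V$ be an invariant neighborhood of $0$, and let $\xi\in T^*_0V$ be a fixed covector. Let $Z$ be a germ at $\xi$ of an invariant conic coisotropic submanifold. Assume that $T_\xi Z$ is the sum of $T_\xi T^*V^0$ and a Lagrangian subspace of $T^*V'$.

\begin{lem}\label{l:vanish}
Let $\cF\in\Sh(V)$ satisfy $\on{act}^*\cF\simeq\cK\boxtimes\cF$ for a non-trivial rank one local system $\cK$ on $S^1$. If $\Ss(\cF)\subset Z$ near $\xi$, then $\xi\notin\Ss(\cF)$.
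\end{lem}

\begin{proof}
Push $\cF$ forward along $V\times\{0\}\subset V\times\bR$ and replace $\xi$ by $\xi+dt$. So we may assume that a fiber coordinate $\tau$ of $T^*V^0$ equals $1$ at $\xi$. Write points as $(v,y,\eta)$, with $v\in T^*V^0$ and $(y,\eta)\in T^*V'$.

We may transport $\cF$ and $Z$ by any invariant homogeneous Hamiltonian that is defined near $\xi$ and vanishes to second order along $T^*V^0$. Indeed, such a function can be cut off invariantly, and its flow fixes $\xi$. The kernel in (S3) is $S^1$-equivariant by uniqueness, so the hypotheses are preserved.

The flow of $|\eta|^2/\tau$ shears $T^*V'$. After a generic time our Lagrangian subspace is transverse to $\{y=0\}$. We may thus assume that $Z=\{\eta=a(v,y)\}$ with $a$ homogeneous and equivariant. In particular $a(v,0)=0$. With the convention $\{\eta_i,y_j\}=\delta_{ij}$, coisotropy reads
\[
\partial_{y_i}a_j-\partial_{y_j}a_i=\{a_i,a_j\}.
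\]
For $0\leq r\leq1$ put $\varphi_i=\eta_i-ra_i(v,ry)$ and $f_r=-\sum_jy_ja_j(v,ry)$. The identity above gives
\[
\{f_r,\varphi_i\}=a_i+r\sum_jy_j\partial_{y_j}a_i=-\partial_r\varphi_i.
\]
So the flow of $f_r$ carries $\{\eta=0\}$ to $Z$, and we may assume that $Z=\{\eta=0\}$.

By \cite[Prop.~6.6.2]{KS}, in the category localized at $\xi$ the sheaf $\cF$ is now isomorphic to a sheaf $\cG$ pulled back from $V^0$. By \cite[Thm.~6.1.2]{KS}, the maps $\cG\to\cF$ in that category form the vector space $E=H^0\mu hom(\cG,\cF)_\xi$. Since $\cG$ is equivariant, $\mu hom(\cG,\cF)$ transforms under $S^1$ by $\cK$. Restricting to $S^1\times\{\xi\}$, we find that $E\otimes\cK$ is a constant local system. Hence $E=0$. As $E$ contains an isomorphism, $\xi\notin\Ss(\cF)$.
\end{proof}

\subsection{Vanishing of unstable sheaves}

\begin{proof}[Proof of Theorem \ref{t:generic}]
By Theorem \ref{t:main}, it suffices to rule out a non-zero unstable sheaf $\cF$ on $\Bun_s$.

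\step1 The Harder--Narasimhan strata are ordered by the norms of their types, which form a discrete set. Take a lowest stratum meeting $\Ss(\cF)$. Since $\Ss(\cF)$ is closed, it contains the associated graded $\xi=(P,\phi)$ of one of its points in this stratum. Near $\xi$, the set $\Ss(\cF)$ lies in the stratum.

Lift $\xi$ to a level atlas $U$. The grading gives a cocharacter $\nu:\bG_m\to H$ fixing $\xi$, and we linearize its action on a ball in $U$. Let $Z^+\subset T^*U$ be the germ at $\xi$ of the attracting manifold; it is coisotropic. Let $H^{\geq0}$ and $H^-$ be the subgroups of non-negative and negative weights.

By the definition of a $\Theta$-stratum and the description of filtrations in a quotient stack \cite[\S\S1.4, 2.1]{HL}, the action map
\[
H\times^{H^{\geq0}}(Z^+\cap\mu^{-1}(0))\to T^*U
\]
embeds a neighborhood of $(1,\xi)$ as a neighborhood of $\xi$ in the stratum. In particular $\fh^-\to T_\xi T^*U$ is injective.

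\step2 Let $\mu^-$ be the moment map of $H^-$. The symplectic form pairs negative weights with positive ones, so $\mu^-|_{Z^+}$ is a submersion at $\xi$. Therefore
\[
Z=H^-\cdot\bigl(Z^+\cap(\mu^-)^{-1}(0)\bigr)
\]
is a smooth conic $S^1$-invariant germ of the same dimension as $Z^+$. It contains the stratum and the fixed locus.

At a point $z\in Z^+\cap(\mu^-)^{-1}(0)$, the space $I=\fh^-\cdot z$ is isotropic and $T_zZ=(T_zZ^+\cap I^\perp)+I$. Thus
\[
(T_zZ)^\perp=\bigl((T_zZ^+)^\perp\cap I^\perp\bigr)+I\subset T_zZ,
\]
so $Z$ is coisotropic. Counting dimensions, we see that it satisfies the hypothesis of Lemma \ref{l:vanish}.

\step3 The cocharacter grades $\fg_P=\bigoplus_j\fg_j$, with $\fg_{-j}\simeq\fg_j^*$. By Riemann--Roch it acts on $\cL_P$ with weight
\[
w=\sum_jj\,\chi(\fg_j)=\sum_jj\deg\fg_j.
\]
This is non-zero, because the Harder--Narasimhan reduction is destabilizing. After trivializing $\cL$ on the ball, $\cF$ transforms under $S^1$ by a local system with monodromy $q^{\pm w}\neq1$. Lemma \ref{l:vanish} gives $\xi\notin\Ss(\cF)$, a contradiction.
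\end{proof}

\section{Additional results}\label{s:nogo}

\subsection{There is no single-valued cone}

\begin{proof}[Proof of Theorem \ref{t:nogo}]
\step1 Suppose that such a cone exists. It has only zero above the zero section, so its $T^*S$-component is locally bounded in terms of the relative component. Being closed, it is then the graph of a continuous section.

Let $X$ be a fiber at which $S\to\fM_g$ is submersive. Choose a root homomorphism $SL_2\to G$ and an equivariant splitting $\mathfrak{sl}_2^*\to\fg^*$. Given an $SL_2$-Higgs bundle $(E,\phi)$ on $X$, we induce it to $G$, lift it to the cone, and pull the lift back to $\Bun_{SL_2}$. We then restrict to a complement of the kernel of $T_sS\to T_X\fM_g$. The result is a lift
\[
v_{E,\phi}\in H^0(X,\At(E)^*\otimes\omega_X)
\]
of $\phi$, compatible with isomorphisms and continuous in families.

\step2 Fix a holomorphic $1$-form $\alpha$ with simple zeros. For a line bundle $L$, take $E=L\oplus L^{-1}$ and $\phi=\on{diag}(\alpha,-\alpha)$. A meromorphic connection $\nabla$ on $L$ gives a meromorphic splitting of $\At(E)$, hence a quadratic differential $v_{E,\phi}(\nabla)$. Adding a $1$-form $a$ to $\nabla$ changes it by a fixed non-zero multiple of $a\alpha$.

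So there is a unique $\nabla_L$ with $v_{E,\phi}(\nabla_L)=0$. It has at most simple poles, located at the zeros of $\alpha$. Its residues depend continuously on $L$.

\step3 Let $z$ be a zero of $\alpha$. We claim that $\nabla_{L(z)}=\nabla_L$ away from $z$. For $c\in\mathbb P^1$, let $E_c$ be the upper modification of $L\oplus L^{-1}(-z)$ at $z$ in the direction $c$. These are $SL_2$-bundles, all identified away from $z$, with
\[
E_0=L(z)\oplus L(z)^{-1},\qquad E_\infty=L\oplus L^{-1}.
\]
Since $\alpha(z)=0$, the field $\phi$ is regular on every $E_c$. The $(E_c,\phi)$ with $c\in\bC^\times$ are isomorphic to each other through constant diagonal matrices, and these preserve diagonal connections. So $v_{E_c,\phi}(\nabla_L)$ is independent of $c\in\bC^\times$. By continuity it has the same value at $0$ and at $\infty$, which proves the claim.

As $g\geq2$, the form $\alpha$ has a second zero $z'$. Applying the claim repeatedly, we get
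\[
\on{Res}_z\nabla_{\mathcal O(kz-kz')}=\on{Res}_z\nabla_{\mathcal O}-k\qquad(k\in\mathbb Z).
\]
This is impossible for a continuous function on the compact space $\on{Pic}^0(X)$.
\end{proof}

\end{document}
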